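# Isomorphisms and normal bases of finite fields in almost linear time

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a Las Vegas algorithm that computes an isomorphism between any two explicitly given degree-$n$ extensions of $\mathbb F_q$ in an expected $n^{1+o(1)}(\log q)^{5+o(1)}$ bit operations. The result is unconditional and holds for all $n$ and $q$. The best previous worst-case bounds were quadratic in $n$. Within the same bound we compute embeddings, construct normal elements, and convert between the power basis and any normal basis. The main tool is a closed formula for Hilbert's Theorem 90 at rational torsion points of an elliptic curve. We evaluate it by the trace-and-doubling method that Doliskani and Schost used for root extraction.

## 1. Introduction

Let $k=\mathbb F_q$ have characteristic $p$, and let it be given as a quotient of $\mathbb F_p[Y]$. The *isomorphism problem* is this: given monic irreducible $f,g\in k[X]$ of degree $n$, find a root of $f$ in $k[X]/(g)$. The *embedding problem* is the same question when $\deg f$ divides $\deg g$.

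We count bit operations on a RAM and write
$$\mathsf C_a=n^{1+o(1)}(\log q)^{a+o(1)}.$$
"Cost $\mathsf C_a$" means that for every $\varepsilon>0$ there is an algorithm of cost $O_\varepsilon(n^{1+\varepsilon}(\log q)^{a+\varepsilon})$. Our randomized algorithms always return correct answers, and their costs are expected costs.

### Previous results

**Isomorphisms.** Lenstra [17] solved the problem in deterministic polynomial time, and Allombert [1] made the method practical. Root finding by the algorithm of Kaltofen and Shoup [13], with Kedlaya–Umans modular composition [15], takes time $n^{2+o(1)}$ for fixed $q$. Brieulle, De Feo, Doliskani, Flori and Schost [3] survey and improve the known methods, whose worst-case cost remains at least quadratic in $n$.

Narayanan [18] obtained the bound
$$n^{1+o(1)}\log^{1+o(1)}q+\max_\ell\left(\ell^{\,v_\ell(n)+1+o(1)}\log^{2+o(1)}q+O(\ell\log^5q)\right),$$
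where $\ell$ runs over the primes dividing $n$ but not $q(q-1)$. This is almost linear when $n$ has no large prime factor, but quadratic for a general prime $n$. Its bottleneck is finding a preimage of a rational torsion point under the Lang map of an elliptic curve. Narayanan posed fast inversion of this map as an open problem, with the aim of solving the isomorphism problem in almost linear time. To my knowledge, no subquadratic algorithm for all $n$ was known, even for $q=2$.

**Normal bases.** An element $\alpha$ of a degree-$n$ extension of $k$ is *normal* if $\alpha,\alpha^q,\dots,\alpha^{q^{n-1}}$ is a $k$-basis. Von zur Gathen and Giesbrecht [9] find one in randomized, essentially quadratic time. Kaltofen and Shoup [14] find one, and convert between bases, in subquadratic time. Their baby-step/giant-step method writes down at least $\sqrt n$ field elements, so it costs at least $n^{3/2}$ even with [15]. Giesbrecht, Jamshidpey and Schost [11] recently gave a deterministic, almost quadratic construction, and they review the current bounds.

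### New results

**Theorem 1.** Let $f,g\in k[X]$ be monic and irreducible, with $\deg f$ dividing $n=\deg g$. A root of $f$ in $k[X]/(g)$ can be computed at expected cost $\mathsf C_5$. Apart from a precomputation that depends only on $k$ and $\deg f$, the expected cost is $\mathsf C_2$.

For comparison, $\mathsf C_2$ is the cost of computing $X^q\bmod g$ by repeated squaring. The bound $\mathsf C_5$ is that of Couveignes and Lercier [5] for constructing a single irreducible polynomial of degree $n$.

**Theorem 2.** Let $K=k[X]/(f)$ be a field of degree $n$ over $k$. A precomputation of expected cost $\mathsf C_5$ produces a normal element of $K$. After it, each of the following has deterministic cost $\mathsf C_1$, for arbitrary $\alpha,\beta\in K$.

- **(a)** Given $c_0,\dots,c_{n-1}\in k$, compute $\sum_i c_i\alpha^{q^i}$.
- **(b)** Compute the monic polynomial $\sum c_iZ^i\in k[Z]$ of least degree with $\sum c_i\alpha^{q^i}=0$. In particular, decide whether $\alpha$ is normal.
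- **(c)** If $\alpha$ is normal, compute the coordinates of $\beta$ in the basis $(\alpha^{q^i})_i$.
- **(d)** Find $j$ with $\beta=\alpha^{q^j}$, or decide that there is none.

**Corollary 3.** If $q=p^w$, the embedding problem can be solved at expected cost $(nw)^{1+o(1)}(\log p)^{5+o(1)}$. In any fixed characteristic this is almost linear in the bit size of the input.

The exponent of $n$ in these bounds is optimal. No optimality is claimed for the dependence on $\log p$. When $\log p$ is large compared with $n$, the precomputation dominates and older methods can be faster.

### Method

Doliskani and Schost [6] extract roots in a large extension by using the trace to move the problem to a small subfield. The link between the two fields is a sum of partial norms, $1+\lambda+\lambda^{1+Q}+\lambda^{1+Q+Q^2}+\cdots$, where $Q$ is the size of the subfield. They evaluate it with $O(\log n)$ modular compositions by doubling three things together: a power of Frobenius, a partial norm, and the partial sum.

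We run this recursion in the group of an elliptic curve. There a sum of partial traces is, up to sign and a multiple of the full trace, Kolyvagin's derivative operator $D=\sum i\sigma^i$ [16]. Combining $D$ with the characteristic equation of Frobenius gives an explicit Lang preimage (Proposition 7). Its Galois orbit depends only on a trace (Proposition 8). So, as in [6], what remains is a small problem over the base field.

Describing a field by a point $P$ with $\sigma P=P+T$ is due to Couveignes and Lercier [4, 5]. Using such points for isomorphisms is due to Narayanan [18]. The new step is to find the point inside a *given* field in almost linear time.

## 2. Setting and tools

For $n\le2$, both theorems follow from linear algebra and standard root finding. Assume from now on that $n\ge3$. We factor $n$ by trial division.

### The auxiliary field

Let $d$ be the least positive integer coprime to $n$ such that
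$$Q:=q^d\ge16n^8,$$
and put $F=\mathbb F_Q$. Since $n$ has at most $\log_2 n$ prime factors, Chebyshev's estimates give $d=O(\log^2n)$. Replacing $q$ by $Q$ therefore does not change $\mathsf C_a$.

If $d=1$, then $F=k$. Otherwise $\log Q=O(\log^3n)$. In that case we can construct $F$ as a quotient of $\mathbb F_p[Y]$, embed $k$ in it, and convert an element to or from $k$, each in time $(\log n)^{O(1)}$. We ignore these costs.

An irreducible $f\in k[X]$ of degree $n$ stays irreducible over $F$, because $\gcd(d,n)=1$. Put $L=F[X]/(f)$. Let $\sigma$ denote the $Q$-th power map, both on field elements and on points of curves over $F$.

### Results used

**(F1)** Multiplication, transposed modular multiplication, extended gcd, Padé approximation and multipoint evaluation in degree $O(n)$ over $F$ cost $\mathsf C_1$ [8, 22]. So do modular composition and power projection [15, §7]. The latter computes $\lambda(\theta^i)$ for $i<2n$, given $\theta\in L$ and an $F$-linear form $\lambda$ on $L$. All these algorithms are deterministic.

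**(F2)** Let $E/F$ be an elliptic curve, and write $M=\#E(F)=Q+1-t$. Then $|t|\le2\sqrt Q$ and $\sigma^2-t\sigma+Q=0$ on $E$. Nonzero endomorphisms are surjective on $E(\bar F)$. See [23]. Our choice of $Q$ gives $M\ge8n$.

**(F3)** The number $M$ can be computed in time $(\log Q)^{5+o(1)}$, by Schoof's algorithm [21] with fast arithmetic. For $p=2,3$ one may use [7].

Section 4 also uses a counting theorem of Howe, which is stated there. Curves are given by general Weierstrass equations, so no characteristic is excluded.

The first lemma is standard; compare [22].

**Lemma 4.** Let $\theta\in L$ have minimal polynomial $\mu$ over $F$. Each of the following can be computed at deterministic cost $\mathsf C_1$:

1. the polynomial $\mu$;
2. given $\beta\in F(\theta)$, a polynomial $h$ of degree less than $\deg\mu$ with $h(\theta)=\beta$;
3. given a linear form $\lambda$, an element $\gamma\in L$, and at most $n$ elements $a\in F$ different from $\theta$, all the values $\lambda(\gamma/(a-\theta))$.

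*Proof.* The sequence $\lambda(\gamma\theta^i)$ satisfies the linear recurrence given by $\mu$. Hence
$$\sum_{i\ge0}\lambda(\gamma\theta^i)Z^{-i-1}=\frac{B_\gamma(Z)}{\mu(Z)},\qquad \deg B_\gamma<\deg\mu .$$
The polynomial $B_\gamma$ is $F$-linear in $\gamma$, and shifting the series gives
$$ZB_\gamma=\lambda(\gamma)\mu+B_{\theta\gamma}.\tag{1}$$
By (F1) we can compute $2n$ terms of the series. This gives $B_\gamma$ once $\mu$ is known.

For parts 1 and 2, choose $\lambda$ with $\lambda(1)=1$. Then $B_1\neq0$. Since $\mu$ is irreducible, $B_1/\mu$ is in lowest terms, and Padé approximation recovers $\mu$. By (1), $B_{h(\theta)}\equiv hB_1\pmod\mu$. Thus $h=B_\beta/B_1\bmod\mu$.

For part 3, apply (1) to $\delta=\gamma/(a-\theta)$ to get $(Z-a)B_\delta=\lambda(\delta)\mu-B_\gamma$. Therefore $\lambda(\delta)=B_\gamma(a)/\mu(a)$, and multipoint evaluation finishes the computation. ∎

Define the operators
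$$N=\sum_{i=0}^{n-1}\sigma^i,\qquad D=\sum_{i=0}^{n-1}i\,\sigma^i .$$
The next lemma is the elliptic version of [6, Algorithm 1], which builds on [10].

**Lemma 5.** Given $E/F$ and $R\in E(L)$, the points $NR$ and $DR$ can be computed at cost $\mathsf C_2$.

*Proof.* Put
$$X_j=X^{Q^j}\bmod f,\qquad N_j=\sum_{i<j}\sigma^iR,\qquad D_j=\sum_{i<j}i\,\sigma^iR.$$
Then $N_1=R$ and $D_1=O$, and $X_1$ costs $\mathsf C_2$ by repeated squaring. Splitting each sum at index $i$ gives
$$X_{i+j}=\sigma^iX_j,\qquad N_{i+j}=N_i+\sigma^iN_j,\qquad D_{i+j}=D_i+\sigma^i(D_j+iN_j).$$
Once $X_i$ is known, applying $\sigma^i$ to an element of $L$ is one modular composition. Following the binary expansion of $n$, we reach $(X_n,N_n,D_n)$ with $O(\log n)$ compositions and $O(\log^2n)$ additions in $E(L)$. Each of these costs $\mathsf C_1$. ∎

The same recursion computes traces of field elements. That computation and Lemma 4 work over $k$ as well as over $F$.

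**Lemma 6.** A uniformly random point of $E(L)\setminus E[2]$ can be sampled at expected cost $\mathsf C_2$. For $E(F)\setminus E[2]$ the expected cost is $(\log Q)^{2+o(1)}$.

*Proof.* Choose $x\in L$ uniformly. The Weierstrass equation becomes a monic quadratic $h(y)\in L[y]$. If $h$ has two distinct roots in $L$, choose one uniformly. Otherwise start again. This samples $E(L)\setminus E[2]$ uniformly. By Hasse's bound, at least $(\#E(L)-4)/2\ge|L|/3$ values of $x$ succeed.

The same procedure works over $F$, where a quadratic is solved in expected time $(\log Q)^{2+o(1)}$ [8, Ch. 14].

Over $L$ we solve the quadratic as in [13]. Discard $h$ if its discriminant is zero, and otherwise put $A=L[y]/(h)$. The map $\sigma^j$ on $A$ is determined by $X_j$ and $\sigma^j(y)$, and applying it takes two modular compositions. So the doubling recursion works in $A$.

The polynomial $h$ splits exactly when $\sigma^n(y)=y$. In that case $A\simeq L\times L$. For uniform $b\in A$, the element $\sum_{i<n}\sigma^ib=c_0+c_1y$ is uniform in $F\times F$. With probability $1-1/Q$ its two components $z_1,z_2$ differ, which means $c_1\ne0$. The $z_i$ are the roots of its characteristic polynomial over $L$, which is a quadratic with coefficients in $F$. We solve this quadratic and obtain the roots $(z_i-c_0)/c_1$ of $h$. ∎

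## 3. An explicit Hilbert 90

**Proposition 7.** Let $E/F$ be an elliptic curve with $M=\#E(F)=Q+1-t$ divisible by $n$. Put $m=M/n$. For $R\in E(L)$ define
$$\boxed{\,P=(t-1)R-\sigma R-m\,DR.\,}$$
Then
$$\sigma P-P=m\,NR\qquad\text{and}\qquad nP=(Q-1)\,NR.$$

*Proof.* We compute with polynomials in $\sigma$ acting on $E(L)$, where $\sigma^n=1$. Telescoping gives
$$(\sigma-1)D=n-N.$$
Put $\rho=t-1-\sigma$. The characteristic equation gives
$$(\sigma-1)\rho=-\sigma^2+t\sigma-t+1=Q+1-t=M.$$
We have $P=(\rho-mD)R$, and
$$(\sigma-1)(\rho-mD)=M-m(n-N)=mN.$$
This is the first identity. For the second,
$$n(\rho-mD)=n\rho-MD=n\rho-\rho(\sigma-1)D=\rho N.$$
The point $NR$ lies in $E(F)$. There $\rho$ acts as $t-2=Q-1-M$, and $M$ acts as zero. ∎

Call $E$ **good** if $E(F)[n]\simeq\mathbb Z/n\mathbb Z$. Write $M=M_0M_1$, where every prime factor of $M_0$ divides $n$ and $\gcd(M_1,n)=1$. Let $H=M_1E(F)$, the subgroup of order $M_0$. Then $E$ is good exactly when $n\mid M$ and $H$ is cyclic.

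A **marked curve** is a triple $(E,M,G)$ in which $E$ is good and $G$ generates $H$. For a marked curve, put
$$T=mG=M_1(M_0/n)G.$$
This point has order $n$, so it generates $E(F)[n]$.

**Proposition 8.** Let $(E,M,G)$ be a marked curve.

1. The map $N:E(L)\to E(F)$ is surjective.
2. The solutions $P\in E(L)$ of
$$\sigma P=P+T,\qquad nP=(Q-1)G\tag{2}$$
form exactly one orbit under $\sigma$.
3. If $P\in E(L)$ satisfies $\sigma P=P+T$, then $L=F(x(P))$.

*Proof.* (1) As an endomorphism of $E$, the operator $N$ is nonzero, because $(\sigma-1)N=\sigma^n-1\neq0$. So each $S\in E(F)$ equals $NR$ for some $R\in E(\bar F)$. Then $(\sigma^n-1)R=(\sigma-1)S=O$, so $R\in E(L)$.

(2) Choose $R$ with $NR=G$. Proposition 7 gives a solution $P$. Its conjugates are solutions too, since $T$ and $G$ are rational. If $P'$ is another solution, then $P'-P$ is fixed by $\sigma$ and killed by $n$. Hence $P'=P+iT=\sigma^iP$ for some $i$.

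(3) Clearly $P\ne O$. If $\sigma^i$ fixes $x(P)$, then $P+iT=\pm P$. The minus sign would make $2P$ rational. That would give $2T=(\sigma-1)(2P)=O$, contrary to $n\ge3$. Hence $iT=O$, so $n\mid i$. ∎

Thus a marked curve singles out one conjugacy class of generators in *every* presentation of the degree-$n$ extension of $F$.

## 4. Finding a marked curve

Let $\varphi$ be Euler's function, and let $\psi(n)=n\prod_{\ell\mid n}(1+1/\ell)$, the product being over primes. Put $n_1=\gcd(n,Q-1)$. For each $r\mid n_1$, fix a primitive $r$-th root of unity $\zeta_r\in F$. Let $Y_r(E)$ be the number of pairs $(A,B)\in E(F)^2$ such that $A$ has order $r$, $B$ has order $n$, and the Weil pairing satisfies $e_r(A,(n/r)B)=\zeta_r$.

**Theorem (Howe [12, Corollary 3.4 and Proposition 2.3]).** For every $n$, including multiples of $p$, and every $r\mid n_1$,
$$\left|\sum_E\frac{Y_r(E)}{\#\mathrm{Aut}_F(E)}-Q\right|\le2r\,\varphi(n)\psi(n)\sqrt Q,\tag{3}$$
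where $E$ runs over the $F$-isomorphism classes of elliptic curves.

Howe's Corollary 3.4 gives this estimate, with a constant below $1.27$, for the number of $\bar F$-isomorphism classes of such triples $(E,A,B)$. His Proposition 2.3 says that the $F$-forms of each triple have total weight $1$, when each is weighted by the inverse order of its automorphism group. The orbit–stabilizer formula then identifies his count with the sum in (3).

**Proposition 9.** A marked curve can be found at expected cost $\mathsf C_5$.

*Proof.* Let $b(E)$ be the number of points of order $n$ in $E(F)$. Nondegeneracy of the Weil pairing gives $Y_r(E)=r\,b(E)$ if $E[r]\subseteq E(F)$, and $Y_r(E)=0$ otherwise. It also shows that $E(F)$ can contain $(\mathbb Z/\ell)^2$ only if $\ell\mid Q-1$.

A curve is good exactly when $b(E)>0$ and $E(F)$ contains no $(\mathbb Z/\ell)^2$ with $\ell\mid n$ prime. In that case $b(E)=\varphi(n)$. Inclusion–exclusion with the Möbius function therefore gives
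$$\sum_{r\mid n_1}\frac{\operatorname{M\ddot ob}(r)}{r}\,Y_r(E)=\begin{cases}\varphi(n)&\text{if $E$ is good,}\\0&\text{otherwise.}\end{cases}$$
Let $W=\sum_{E\text{ good}}1/\#\mathrm{Aut}_F(E)$, and let $\nu$ be the number of primes dividing $n$. By (3),
$$\varphi(n)W\ge Q\,\frac{\varphi(n_1)}{n_1}-2\cdot2^\nu\varphi(n)\psi(n)\sqrt Q.$$
We have $\varphi(n_1)/n_1\ge\varphi(n)/n$, $2^\nu\le n$, $\psi(n)\le n^2$ and $\sqrt Q\ge4n^4$. Hence
$$W\ge\frac Qn-2n^3\sqrt Q\ge\frac Q{2n}.$$

There are $Q^5$ Weierstrass equations over $F$. The group of admissible coordinate changes has order $(Q-1)Q^3$, so the class of $E$ is represented by $(Q-1)Q^3/\#\mathrm{Aut}_F(E)$ equations. A uniformly random equation thus defines a good curve with probability
$$\frac{(Q-1)W}{Q^2}\ge\frac1{4n}.$$

Now repeat the following trial.

1. Choose a random Weierstrass equation, and reject it if it is singular.
2. Compute $M$ by (F3), and reject unless $n\mid M$.
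3. Sample $U\in E(F)\setminus E[2]$ and put $G=M_1U$. Accept if $(M_0/\ell)G\ne O$ for every prime $\ell\mid n$.

Acceptance proves that $G$ has order $M_0$, so the output is a marked curve.

On a good curve, a fraction $\varphi(M_0)/M_0=\varphi(n)/n$ of all $U\in E(F)$ yield a generator of $H$. We omit at most four points, and $M\ge8n$. So step 3 accepts with probability at least $\varphi(n)/(2n)$.

Since $n/\varphi(n)=O(\log n)$, the expected number of trials is $O(n\log n)$. Each has expected cost $(\log Q)^{5+o(1)}$. ∎

## 5. Isomorphisms and embeddings

**Proposition 10.** Given a marked curve and $L=F[X]/(f)$, a solution of (2) can be computed at expected cost $\mathsf C_2$.

*Proof.* The algorithm has three steps.

1. Sample $R_0\in E(L)\setminus E[2]$ until $G_0=M_1NR_0$ generates $H$.
2. Find $0\le e<M_0$ with $eG_0=G$, and put $R=eM_1R_0$.
3. Return $P=(t-1)R-\sigma R-m\,DR$.

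By construction $NR=G$, so Proposition 7 proves correctness.

The homomorphism $M_1N:E(L)\to H$ is surjective by Proposition 8. As in the previous proof, each attempt in step 1 succeeds with probability at least $\varphi(n)/(2n)$. By Lemmas 5 and 6, step 1 has expected cost $\mathsf C_2$.

The discrete logarithm in step 2 lies in $E(F)$, and all prime factors of $M_0$ are at most $n$. We use the recursive form of the Pohlig–Hellman method [19]. A logarithm in a cyclic group of order $ab$ reduces, with $O(\log ab)$ group operations, to one in order $a$ and one in order $b$. Split the list of prime factors of $M_0$, with multiplicity, into halves recursively, and use exhaustive search in prime order. This takes $O((n+\log\log Q)\log Q)$ operations in $E(F)$, which is within $\mathsf C_2$.

The remaining work is Lemma 5 and a constant number of multiplications of points of $E(L)$ by integers of $O(\log Q)$ bits. This costs $\mathsf C_2$. ∎

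**Proof of Theorem 1.** Suppose first that $\deg f=\deg g=n$. Find a marked curve by Proposition 9. This is the precomputation.

Apply Proposition 10, with this same marked curve, to $L_1=F[X]/(f)$ and to $L_2=F[X]/(g)$. Call the resulting points $P_1$ and $P_2$.

Any $F$-isomorphism $L_1\to L_2$ sends $P_1$ to a solution of (2), hence to a conjugate of $P_2$. Composing it with a power of $\sigma$ gives an $F$-isomorphism $\iota$ with $\iota(x(P_1))=x(P_2)$.

By Proposition 8, $x(P_1)$ generates $L_1$. Use Lemma 4 to find $h\in F[Z]$ with $h(x(P_1))=X$ in $L_1$. One modular composition then gives
$$h(x(P_2))=\iota(X),$$
which is a root of $f$ in $L_2$. Since $f$ already splits in the subfield $k[X]/(g)$, this root has its coefficients in $k$. The cost after the precomputation is $\mathsf C_2$.

Now let $r=\deg f$ be a proper divisor of $n$. Choose a uniform element of $k[X]/(g)$, and compute by doubling its trace $\gamma$ to the subfield of degree $r$. The element $\gamma$ is uniform in that subfield, so it generates the subfield with probability at least $1/2$. Compute its minimal polynomial $g_1$ by Lemma 4, and repeat until $\deg g_1=r$.

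Find a root $h(Z)$ of $f$ in $k[Z]/(g_1)$ by the equal-degree case, and return $h(\gamma)$. The additional expected cost is $\mathsf C_2$. ∎

**Remark.** Given the marked curve, the algorithm uses an expected $(\log n)^{O(1)}$ modular compositions and power projections, plus $\tilde O(n\log Q)$ operations in $F$. It therefore remains subquadratic in $n$ if [15] is replaced by the algebraic algorithms of [2, 22] with fast matrix multiplication.

## 6. Normal bases

We use a version of the elliptic normal basis of Couveignes and Lercier [4]. Proposition 10 lets us place it inside the given field. We prove all the properties we need. Write $\mathrm{Tr}$ for the trace from $L$ to $F$.

**Proposition 11.** After a precomputation of expected cost $\mathsf C_5$, we have a normal element $\theta$ of $L/F$ such that the isomorphism
$$\Phi:F[Z]/(Z^n-1)\to L,\qquad\sum_jc_jZ^j\mapsto\sum_jc_j\sigma^j\theta,$$
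and its inverse can be evaluated at deterministic cost $\mathsf C_1$.

*Proof.* Compute a marked curve and a point $P\in E(L)$ with $\sigma P=P+T$. By random sampling, find $U\in E(F)$ with $nU\ne O$. Only $n$ of the at least $8n$ rational points fail this test. If $nP=O$, replace $P$ by $P+U$.

We now have $\sigma P=P+T$ and $nP\ne O$. Write $P=(\xi,\eta)$. By Proposition 8, $\xi$ generates $L$. Indices below are taken modulo $n$.

*Step 1: a space of functions isomorphic to $L$.* Let $V$ be the space of functions in $F(E)$ with at most simple poles at the points $iT$ and no other poles. By Riemann–Roch, $\dim V=n$.

Suppose a nonzero $v\in V$ vanishes at $P$. It then vanishes at all $n$ conjugates $P+iT$, so
$$\operatorname{div}v=\sum_i[P+iT]-\sum_i[iT].$$
The points of a principal divisor sum to $O$, so $nP=O$, a contradiction. Hence evaluation at $P$ is an isomorphism $V\to L$.

*Step 2: a basis of $V$.* For $i\ne0$, write $-iT=(x_i,y_i)$ and put
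$$v_i=\frac{y-y_i}{x-x_i},\qquad w_i=v_i-v_i(U).$$
Also put $w_0=0$. The function $v_i$ has simple poles at $O$ and $iT$, and no others. This includes the case $2iT=O$, where the denominator has a double zero at $iT$ and the numerator has a simple zero.

Each difference $v_i-y/x$ is regular at $O$. Scale the invariant differential $\omega$ so that $(y/x)\omega$ has residue $-1$ at $O$. Then $w_i\omega$ has residue $-1$ at $O$, and so residue $1$ at $iT$. Every $v\in V$ therefore satisfies
$$v=v(U)+\sum_{i\ne0}\operatorname{Res}_{iT}(v\omega)\,w_i.\tag{4}$$
Indeed, the difference of the two sides has at most one simple pole, so it is constant, and it vanishes at $U$. Thus $1,w_1,\dots,w_{n-1}$ is a basis of $V$.

*Step 3: the normal element.* Let $u=w_1+a$, with $a\in\{0,1\}$ to be chosen. Put $\theta=u(P)$ and $s_j=u(U+jT)$.

The function $A\mapsto u(A+jT)$ lies in $V$. Since $\omega$ is translation invariant, its residues are $1$ at $(1-j)T$ and $-1$ at $-jT$. Apply (4) and evaluate at $P$ to get
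$$\sigma^j\theta=w_{1-j}(P)-w_{-j}(P)+s_j.\tag{5}$$
By Steps 1 and 2, the conjugates of $\theta$ together with $1$ span $L$. So $\theta$ is normal whenever $\mathrm{Tr}\,\theta\ne0$, because then $1$ is in the span of the conjugates.

If $p\nmid n$, changing $a$ from $0$ to $1$ changes the trace by $n\neq0$, so one of the two choices works. If $p\mid n$, then $\mathrm{Tr}\,1=0$. The trace is not identically zero on $L$, so the spanning property forces $\mathrm{Tr}\,\theta\ne0$.

By (5), $\mathrm{Tr}\,\theta=\sum_js_j$. All the values $x_i$, $y_i$, $v_i(U)$ and $s_j$ take $O(n)$ operations in $F$ to compute.

*Step 4: evaluating $\Phi$.* Put $b_i=c_{1-i}-c_{-i}$. By (5),
$$\Phi(c)=\sum_jc_js_j-\sum_{i\ne0}b_iv_i(U)+\eta\sum_{i\ne0}\frac{b_i}{\xi-x_i}-\sum_{i\ne0}\frac{b_iy_i}{\xi-x_i}.$$
Form the last two sums as rational functions of an indeterminate, by adding fractions along a balanced binary tree. Their numerators and denominators have degree less than $n$. Evaluate these at $\xi$ by modular composition. The denominators do not vanish, since $\xi\notin F$. The cost is $\mathsf C_1$.

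*Step 5: evaluating $\Phi^{-1}$.* Define
$$\Psi(\beta)=\sum_j\mathrm{Tr}(\beta\,\sigma^j\theta)\,Z^j\ \in F[Z]/(Z^n-1).$$
This map is bijective, because the trace pairing is nondegenerate. It also satisfies $\Psi(\sigma\beta)=Z\Psi(\beta)$, so $\Psi(\Phi(c))=c\,\Psi(\theta)$. It follows that $\Psi(\theta)$ is a unit and
$$\Phi^{-1}(\beta)=\Psi(\beta)/\Psi(\theta).$$
By (5), $\Psi(\beta)$ is obtained in $O(n)$ operations from the values
$$\mathrm{Tr}\,\beta,\qquad\mathrm{Tr}\frac{\beta}{\xi-x_i},\qquad\mathrm{Tr}\frac{\beta\eta}{\xi-x_i}\qquad(i\ne0).$$
The values of $\mathrm{Tr}$ on the power basis are the first $n$ coefficients of the expansion of $f'/f$ at infinity. Part 3 of Lemma 4 then gives all the displayed values at cost $\mathsf C_1$. ∎

**Proof of Theorem 2.** We have $L=K\otimes_kF$. Choose $e$ with $de\equiv1\pmod n$. Then $\sigma^e$ generates $\mathrm{Gal}(L/F)$ and restricts to the $q$-th power map on $K$. After permuting coordinates in Proposition 11, we may assume that multiplication by $Z$ corresponds to $\sigma^e$.

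Write $\hat\alpha=\Phi^{-1}(\alpha)$. For $\alpha\in K$ and $c=\sum c_iZ^i\in F[Z]$,
$$\sum_ic_i\alpha^{q^i}=\Phi(c\,\hat\alpha).$$
This proves (a).

The polynomials in $F[Z]$ that annihilate $\alpha$ in this way are the multiples of $(Z^n-1)/\gcd(Z^n-1,\hat\alpha)$. Elements of $K$ are linearly independent over $k$ if and only if they are linearly independent over $F$ in $L$. So the monic annihilator of least degree is the same over both fields. This proves (b).

If $\alpha$ is normal, then $\hat\alpha$ is a unit. The coordinate polynomial of $\beta$ is then $\hat\beta/\hat\alpha$. It has coefficients in $k$ by uniqueness of coordinates. This proves (c).

A uniform element of $K$ is normal with probability $\Omega(1/\log n)$, uniformly in $q$ [9]. During the precomputation we sample elements and test them by (b) until we find a normal one.

For (d), use (c) to write $\alpha$ and $\beta$ in this normal basis. Then $\beta=\alpha^{q^j}$ exactly when the coordinate vector of $\beta$ is the cyclic shift by $j$ of that of $\alpha$. Linear-time string matching finds such a $j$, if one exists, with $O(n)$ comparisons. ∎

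## 7. Small characteristic

**Proof of Corollary 3.** Put $K_1=k[X]/(f)$ and $K_2=k[X]/(g)$. Each is a quotient of $\mathbb F_p[Y,X]$ by a triangular set of two polynomials. For such an algebra of dimension $\delta$, Poteaux and Schost [20, §3] perform modular composition and power projection over $\mathbb F_p$ in $\delta^{1+o(1)}(\log p)^{1+o(1)}$ bit operations. Multiplication and its transpose satisfy the same bound. So the proof of Lemma 4 applies to $K_i/\mathbb F_p$.

A random element generates $K_i$ over $\mathbb F_p$ with probability at least $1/2$, and the degree of its minimal polynomial $\mu_i$ certifies this. We obtain isomorphisms $K_i\simeq\mathbb F_p[Z]/(\mu_i)$ that can be evaluated in both directions at cost $(nw)^{1+o(1)}(\log p)^{1+o(1)}$.

Theorem 1 over $\mathbb F_p$ now gives an embedding $\iota:K_1\to K_2$, which need not fix $k$. Let $\kappa$ be the class of $Y$, which generates $k$ over $\mathbb F_p$. The elements $\iota(\kappa)$ and $\kappa$ of $K_2$ have the same minimal polynomial over $\mathbb F_p$. So Theorem 2(d), applied over $\mathbb F_p$, finds $j$ with $\iota(\kappa)^{p^j}=\kappa$.

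The embedding $a\mapsto\iota(a)^{p^j}$ fixes $k$. Hence $\iota(X)^{p^j}$ is a root of $f$ in $K_2$, and Theorem 2(a) computes it. Every step is within the stated bound. ∎
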